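\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.12in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{{\boldsymbol\varepsilon}}

\title[Counterexamples to the Lagrange form of $p$-adic Littlewood]{The Lagrange form of the $p$-adic Littlewood conjecture fails over the Eisenstein integers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

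\begin{abstract}
The $p$-adic Littlewood conjecture says that the multiples $p^k\alpha$ of a real
number are never badly approximable with a common constant. Its Lagrange form is
the stronger statement that
$$
 \inf_{k\ge0}\ \liminf_{|q|\to\infty}|q|\,\|qp^k\alpha\|=0
$$
for every $\alpha$. We show that for complex numbers, approximated by ratios of
Eisenstein integers, the Lagrange form is false at every prime.

The main step disproves the corresponding $p$-adic analogue of the
Cassels--Swinnerton-Dyer conjecture on products of linear forms. From a
substitution tiling with three labels we construct uncountably many products of
two complex forms and one $p$-adic form that are bounded away from zero at
nonzero integer points.
\end{abstract}

\maketitle

\section{Introduction}

For real $x$, let $\|x\|=\min_{a\in\Z}|x-a|$. Littlewood conjectured that
$\liminf_{q\to\infty}q\|q\xi\|\,\|q\zeta\|=0$ for all real $\xi,\zeta$. Bandi,
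Fregoli and Kleinbock \cite{BFK} proposed a uniform strengthening, which
Schleischitz \cite{Schleischitz} disproved. Shulga \cite{Shulga} showed that the
counterexamples with a badly approximable coordinate have Hausdorff dimension at
least $3/2$. Neckrasov, Wu and Yang \cite{NWY} showed that the counterexamples
form a winning set. The exceptions to Littlewood's conjecture itself have dimension
zero, by the measure rigidity theorem of Einsiedler, Katok and Lindenstrauss
\cite{EKL}. Rigidity does not obstruct the uniform counterexamples because their
orbits under the rank two diagonal group need only be bounded along a sparse family
of segments.

This paper treats a strengthening whose counterexamples must stay in one compact set
on half-strips of every width. The $p$-adic Littlewood conjecture of de Mathan and
Teuli\'e \cite{dMT} states that $\inf_{q\ge1}q\,|q|_p\|q\alpha\|=0$ for every real
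$\alpha$. Equivalently,
\begin{equation}\label{eq:pLC}
 \inf_{k\ge0}\ \inf_{q\ge1}q\|qp^k\alpha\|=0.
\end{equation}
Replacing the inner infimum by the Lagrange constant
$c(x)=\liminf_{q\to\infty}q\|qx\|$ gives the \emph{Lagrange form}
\begin{equation}\label{eq:LF}
 \inf_{k\ge0}c(p^k\alpha)=0.
\end{equation}

Einsiedler and Kleinbock \cite{EK} proved \eqref{eq:pLC} outside a set of dimension
zero. Einsiedler, Fishman and Shapira \cite{EFS} proved that \eqref{eq:LF} holds for
every real $\alpha$ if the powers of $p$ are replaced by all positive integers; see
also \cite{BBEK}. Vitorino and Vukusic \cite{VV} study \eqref{eq:LF} for $p=2$
under the name of the $B$-variant. Over finite fields of odd characteristic, the
function field analogue of \eqref{eq:pLC} is false \cite{ANL,LS}.

We work in characteristic zero. Put
$$
 \theta=\sqrt{-3},\qquad \omega=\frac{-1+\theta}2,\qquad
 \cO=\Z[\omega],\qquad K=\Q(\omega).
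$$
From now on $\|z\|$ is the distance from $z\in\CC$ to $\cO$, and
$$
 c(z)=\liminf_{q\in\cO,\ |q|\to\infty}|q|\,\|qz\|.
$$
For a prime $\varpi$ of $\cO$, let $\cO_\varpi\subset K_\varpi$ be the completions,
with absolute value normalized by $|\varpi|_\varpi=|\varpi|^{-1}$. Our main result
is that the analogue of \eqref{eq:LF} fails at every prime.

\begin{theorem}\label{thm:main}
For every prime $\varpi$ of $\cO$ there are $\kappa>0$ and uncountably many
$\alpha\in\CC$ such that
$$
 c(\varpi^k\alpha)\ge\kappa\qquad\text{for all }k\ge0.
$$
\end{theorem}

In terms of the Littlewood product this reads as follows.

\begin{corollary}\label{cor:main}
For every prime $\varpi$ of $\cO$ there are $\alpha\in\CC$, $\kappa>0$ and a
positive function $\psi$ tending to infinity such that
$$
 |q|\,|q|_\varpi\,\|q\alpha\|\ge\kappa
$$
for every nonzero $q\in\cO$ with $|q|_\varpi^{-1}\le\psi(|q|)$.
\end{corollary}

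The essential case is that of a prime $\varpi$ dividing a rational prime
$p\equiv1\pmod3$. Then $K_\varpi=\Q_p$, as in the real problem. We deduce this case
from a construction of products of linear forms.

\begin{theorem}\label{thm:forms}
Let $\varpi\nmid2$ be a prime of $\cO$. There is $\kappa>0$ such that, for
uncountably many $\alpha\in\CC$, one can find $\alpha'\in\CC$ and
$\beta\in\cO_\varpi$ with
\begin{equation}\label{eq:forms}
 |x-\alpha y|\,|x-\alpha'y|\,|x-\beta y|_\varpi\ge\kappa
 \qquad\text{for all nonzero }(x,y)\in\cO^2.
\end{equation}
In particular, $\alpha$ can be transcendental.
\end{theorem}

An inequality of the shape \eqref{eq:forms} holds when $\alpha,\alpha'$ are the
complex roots and $\beta$ is a $\varpi$-adic root of an irreducible quadratic
polynomial over $K$. The analogue of the conjecture of Cassels and Swinnerton-Dyer
\cite{CSD}, which Margulis \cite{Margulis} recast in terms of bounded diagonal
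orbits, would say that there are no other examples. Statements of this kind are the
standard dynamical route to Littlewood-type conjectures, and
Theorem~\ref{thm:forms} shows that this one is false.

Irregular bounded orbits of full diagonal groups are known in other settings. Huang
and Shi \cite{HS} found one over function fields. Wang and Wei \cite{WW} found them
in $\operatorname{Sp}_{2m}(\R)/\operatorname{Sp}_{2m}(\Z)$, starting from bounded
geodesics on the modular surface. Our examples come from a two-dimensional
substitution.

We do not settle \eqref{eq:pLC} or \eqref{eq:LF} for real numbers, nor the analogue
of \eqref{eq:pLC} over $\cO$. The argument of Section~\ref{sec:steering} works
equally well over $\Z$, but the matrices of Section~\ref{sec:lower} require cube
roots of unity.

Several ingredients have earlier sources. Mozes \cite{Mozes} described diagonal
orbits by tilings. The local rules in Section~\ref{sec:lower} are a form of
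Hirota's discrete sine-Gordon equation \cite{Hirota}, and are closely related to
Schramm's circle patterns \cite{Schramm}. The idea of looking for a self-similar
solution with finitely many values was suggested by the function field
counterexamples \cite{ANL,LS} and by Bacher's evaluation of certain Hankel
determinants \cite{Bacher}. At primes that are stable under complex conjugation we
need no tiling. There we use circles of badly approximable numbers, which were
studied by Hines \cite{Hines}.

\section{Products of contracting matrices}\label{sec:products}

We write $X\ll Y$ if $X\le CY$ for a constant $C$, and $X\asymp Y$ if
$X\ll Y\ll X$. The Euclidean norm of $v\in\CC^2$ is $|v|$. We identify the line
through $(x,y)$ with $x/y\in\PP(\CC)$, so matrices act by M\"obius maps. A disc
means a round disc on the Riemann sphere.

For distinct $\alpha,\alpha'\in\PP(\CC)$, choose linear forms $\ell,\ell'$ of
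determinant $\pm1$ vanishing on $\alpha,\alpha'$ respectively. The function
$F_{\alpha,\alpha'}(v)=|\ell(v)\ell'(v)|$ does not depend on this choice. For finite
$\alpha,\alpha'$,
\begin{equation}\label{eq:F}
 F_{\alpha,\alpha'}(x,y)=\frac{|x-\alpha y|\,|x-\alpha'y|}{|\alpha-\alpha'|}.
\end{equation}
A matrix $\gamma\in\SL_2(\CC)$ is loxodromic if its spectral radius exceeds $1$. We
denote its attracting and repelling fixed points by $\gamma^+$ and $\gamma^-$, and
put $F_\gamma=F_{\gamma^+,\gamma^-}$. If $\gamma\in\SL_2(\cO)$ is loxodromic, its
eigenvalues are not in $K$, since all units of $\cO$ have modulus $1$. Its fixed
points are then the roots of a quadratic polynomial that is irreducible over $K$.

The following standard estimate will be used twice.

\begin{lemma}\label{lem:cone}
Let $C$ be a closed disc contained in an open disc $U$. Let $\cH$ be a bounded set
of matrices in $\SL_2(\CC)$ that map $U$ into $C$. Suppose that $G_m\in\SL_2(\CC)$
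and $G_m^{-1}G_{m+1}\in\cH$ for all $m\in\Z$. Then there are unique points
$\alpha,\alpha'$ with
$$
 G_m^{-1}\alpha\in C,\qquad G_m^{-1}\alpha'\notin U\qquad(m\in\Z).
$$
For $\ell,\ell'$ as above,
\begin{equation}\label{eq:cone}
 |G_m^{-1}v|\asymp\Lambda_m|\ell(v)|+\Lambda_m^{-1}|\ell'(v)|\qquad(v\in\CC^2),
\end{equation}
where $\Lambda_{m+1}\asymp\Lambda_m>0$, and $\Lambda_m\to\infty$ and
$\Lambda_{-m}\to0$ as $m\to\infty$. Consequently
\begin{equation}\label{eq:inf}
 \inf_{m\in\Z}|G_m^{-1}v|^2\asymp F_{\alpha,\alpha'}(v).
\end{equation}
The implicit constants depend only on $C$, $U$ and $\cH$.
\end{lemma}

\begin{proof}
The compact sets $G_mC$ are nested, and so are the complements of the sets $G_mU$.
This gives $\alpha$ and $\alpha'$. The points $G_m^{-1}\alpha$ and
$G_m^{-1}\alpha'$ are uniformly separated. They are therefore the images of
$\infty$ and $0$ under a matrix $B_m$ in a fixed bounded subset of $\SL_2(\CC)$.
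Then
$$
 G_mB_m=G_0B_0\begin{pmatrix}\mu_m&0\\0&\mu_m^{-1}\end{pmatrix}
$$
for some $\mu_m$. This gives \eqref{eq:cone}, with $\Lambda_m$ a constant multiple
of $|\mu_m|$. Since $\cH$ is bounded, $\Lambda_{m+1}\asymp\Lambda_m$.

By the Schwarz--Pick lemma, the elements of $\cH$ contract the hyperbolic metric of
$U$ by a common factor $\rho<1$. For $r\ge0$, the spherical derivative of
$G_m^{-1}G_{m+r}$ at $G_{m+r}^{-1}\alpha$ is thus $O(\rho^r)$. It is also comparable
to $(\Lambda_m/\Lambda_{m+r})^2$, which gives the two limits. Now \eqref{eq:cone}
characterizes $\alpha$ and $\alpha'$ as the directions in which $G_m^{-1}v\to0$ for
$m\to\infty$ and for $m\to-\infty$ respectively. Hence they are unique. Balancing
the two terms in \eqref{eq:cone} proves \eqref{eq:inf}.
\end{proof}

\section{A substitution on the square grid}\label{sec:substitution}

A vertex $(m,n)\in\Z^2$ is called even or odd according to the parity of $m+n$. We
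index the unit squares by their lower left corners and give each square the parity
of that corner. A labelling $e:\Z^2\to\{-1,0,1\}$ of the squares is
\emph{admissible} if it obeys the following two rules.

\begin{enumerate}
 \item[(E)] At every even vertex, the sum of the two labels above it equals the sum
 of the two labels below it.
 \item[(O)] At every odd vertex, the sum of the two labels to its left is congruent
 modulo $3$ to the sum of the two labels to its right.
\end{enumerate}

Rule (E) is an equality of integers. The zero labelling is admissible, and if $e$
is admissible then so is $-e$.

For $a\in\{-1,0,1\}$, let $u,w\in\{-1,0,1\}$ be given by $u\equiv a+1$ and
$w\equiv a-1\pmod3$. Then
\begin{equation}\label{eq:auw}
 a+u+w=0.
\end{equation}
We define a labelling $\sigma e$ by dilating the grid by $3$ and replacing each
square with label $a$ by the block
\begin{equation}\label{eq:blocks}
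 \begin{array}{|r|r|r|}\hline -w&w&a\\\hline -w&0&-u\\\hline a&u&-u\\\hline\end{array}
 \quad\text{if the square is even,}\qquad
 \begin{array}{|r|r|r|}\hline a&w&-w\\\hline -u&0&-w\\\hline -u&u&a\\\hline\end{array}
 \quad\text{if it is odd.}
\end{equation}
The dilation preserves the parity of vertices.

\begin{lemma}\label{lem:substitution}
If $e$ is admissible, then so is $\sigma e$.
\end{lemma}

\begin{proof}
We check three kinds of vertices. All congruences are modulo $3$.

\medskip
\noindent\emph{Vertices inside a block.}
In an even block, the lower left and upper right interior vertices are even. There
(E) reads $-w+0=a+u$ and $w+a=0-u$, and both hold by \eqref{eq:auw}. At the other
two, (O) reads $u\equiv-2u$ and $-2w\equiv w$. An odd block is the mirror image of
an even block in a vertical line. This reflection matches the parities of the
vertices and preserves both rules.

\medskip
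\noindent\emph{Vertices inside a side of a block.}
Each side separates an even block from an odd block. Its interior contains one even
and one odd vertex, and each block contributes two labels at each of them.

Consider a horizontal side. At the even vertex, the two labels of either block have
sum $0$. At the odd vertex, the right label minus the left label is congruent to
$1$ in the even block and to $-1$ in the odd block. So both rules hold.

Consider a vertical side. At the even vertex, the two labels of either block are
equal. At the odd vertex, their sum is $a-w\equiv1$ on the left side of an even
block and on the right side of an odd block. It is $a-u\equiv-1$ on the right side
of an even block and on the left side of an odd block. Again both rules hold.

\medskip
\noindent\emph{Corners of blocks.}
At an even corner the four labels are the same as in $e$. At an odd corner, a label
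$a$ above the vertex is replaced by $-u\equiv-a-1$, and a label $a$ below it by
$-w\equiv-a+1$. Both sides of (O) therefore change sign modulo $3$.
\end{proof}

For a finite sequence of signs $\beps=(\eps_1,\ldots,\eps_j)$, define
$$
 e_\varnothing=0,\qquad e_\beps=\eps_1\,\sigma e_{(\eps_2,\ldots,\eps_j)}.
$$
This labelling is admissible and has period $2\cdot3^j$ in both coordinates. For an
infinite sequence $\beps$, let $e_\beps$ be a pointwise limit of a subsequence of
the labellings attached to its initial segments. It is admissible as well. For odd
$m$, put
$$
 d_e(m)=e(m,0)-e(m-1,0)\pmod 3.
$$

\begin{lemma}\label{lem:row}
Let $\beps$ be finite or infinite and let $e=e_\beps$. Then $e(m-1,0)+e(m,0)=0$ for
every even $m$. Moreover, the values $d_e(1),d_e(3),d_e(5),\ldots$ determine
$\beps$.
\end{lemma}

\begin{proof}
The bottom rows in \eqref{eq:blocks} show that $\sigma$ preserves the first
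property. They also give $d_{\sigma e}(1)=1$ and $d_{\sigma e}(3m)=-d_e(m)$ for odd
$m$. Hence $d_e(3^r)=(-1)^r\eps_1\cdots\eps_{r+1}$ if $\beps$ has more than $r$
terms, and $d_e(3^r)=0$ otherwise.
\end{proof}

\section{Getting a lower bound from a labelling}\label{sec:lower}

In this section we prove Theorem~\ref{thm:forms}. Fix a prime $\varpi\nmid2$ and a
power $t=\varpi^N$ with
$$
 t\equiv1\pmod2,\qquad |t|\ge20.
$$
Implicit constants depend only on $t$. We write $\doteq$ for equality of matrices up
to a nonzero scalar, and put
\begin{gather*}
 P=\begin{pmatrix}1&-t\\0&1\end{pmatrix},\qquad
 Q=\begin{pmatrix}t&-1\\0&1\end{pmatrix},\\
 D(\eta)=\begin{pmatrix}\eta&0\\0&1\end{pmatrix},\qquad
 S(\eta)=\begin{pmatrix}-1&\eta\\\eta&1\end{pmatrix},\qquad
 R(s)=\begin{pmatrix}s&-1\\1&s\end{pmatrix}.
\end{gather*}
Here $\eta$ will be a sixth root of unity, so that $S(\eta)^{-1}\doteq S(\eta)$. We
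shall need the two finite sets
$$
 Z=\{-1,-\omega,-\omega^2\},\qquad \Xi=\{0,\pm\theta,\pm\theta/2\}.
$$

Let $e$ be an admissible labelling. Attach to the square $(m,n)$ the number
$$
 \eta(m,n)=(-1)^{m+n}\omega^{e(m,n)}.
$$
Form a graph whose nodes are the half-edges of the grid, four at each vertex. It has
two kinds of links, each carrying a matrix.

\begin{itemize}
 \item Each edge of the grid gives a link from its half at the even endpoint to its
 half at the odd endpoint. It carries $P$ if the edge is horizontal and $Q$ if the
 edge is vertical.
 \item Each corner of a square with number $\eta$ gives a link from the horizontal
 half-edge to the vertical half-edge bounding that corner. It carries
 $D(\eta^{\pm1})$ if the vertex is odd and $S(\eta^{\pm1})$ if the vertex is even.
 The exponent is $+1$ at the two lower corners of the square and $-1$ at the two
 upper corners.
\end{itemize}

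A link traversed backwards carries the inverse matrix. The \emph{transport} along a
path is the product of its matrices, written from right to left and taken up to
scalars.

\begin{lemma}\label{lem:flat}
The transport along a path depends only on its endpoints. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item The transport between opposite half-edges at an odd vertex is $D(\zeta)$ with
 $\zeta\in Z$. From right to left at $(m,0)$ one has $\zeta=-\omega^{d_e(m)}$.
 \item The transport between opposite half-edges at an even vertex is $R(s)$ with
 $s\in\Xi$. For the horizontal half-edges, $s=0$ if the two labels above the vertex
 have sum $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph is planar. Its faces are an octagon for each square and a quadrilateral
for each vertex. It suffices to show that the transport around each face is trivial.

In the octagon of a square with number $\eta$, go from the vertical half-edge at the
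lower even corner to the vertical half-edge at the upper even corner. The two routes
give
\begin{align*}
 Q^{-1}D(\eta)P\cdot S(\eta)&\doteq
 \begin{pmatrix}\eta&1-\eta t\\0&t\end{pmatrix}
 \begin{pmatrix}-1&\eta\\\eta&1\end{pmatrix},\\
 S(\eta^{-1})\cdot P^{-1}D(\eta)Q&\doteq
 \begin{pmatrix}-\eta&1\\1&\eta\end{pmatrix}
 \begin{pmatrix}\eta t&t-\eta\\0&1\end{pmatrix}.
\end{align*}
Both products on the right equal
$\bigl(\begin{smallmatrix}-\eta^2t&\ 1+\eta^2-\eta t\\\eta t&t\end{smallmatrix}\bigr)$.

At a vertex, denote the labels of the upper right, upper left, lower right and lower
left squares by $a,b,a',b'$. Go from the left half-edge to the right one. If the
vertex is odd, the upper route gives $D(-\omega^{b-a})$ and the lower route gives
$D(-\omega^{a'-b'})$. These agree by (O).

If the vertex is even, the two routes give $S(\omega^a)S(-\omega^b)$ and
$S(-\omega^{-a'})S(\omega^{-b'})$. Multiplication shows that
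$S(\eta)S(\eta')\doteq R\bigl((1+\eta\eta')/(\eta'-\eta)\bigr)$ for $\eta\ne\eta'$.
Hence, for all $a,b\in\{-1,0,1\}$,
\begin{equation}\label{eq:SS}
 S(\omega^a)S(-\omega^b)\doteq S(-\omega^{-a})S(\omega^{-b})\doteq R(s),
 \qquad s=\frac{\omega^{a+b}-1}{\omega^a+\omega^b}.
\end{equation}
The number $s$ depends only on the integer $a+b$. It equals $0$, $\pm\theta$,
$\pm\theta/2$ when $a+b=0$, $\pm1$, $\pm2$ respectively. So the two routes agree by
(E).

These computations give (i) and (ii) for horizontal crossings. A vertical crossing
also passes through the corners of two adjacent squares. One of their numbers is a
cube root of unity and the other lies in $Z$. The transport is therefore $D(\zeta)$
with $\zeta\in Z$, or one of the products in \eqref{eq:SS}.
\end{proof}

A straight move from an odd vertex, through an even vertex, to the next odd vertex
thus has transport $PR(s)P^{-1}=A(s)$ or $QR(s)Q^{-1}\doteq B(s)$, where
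$$
 A(s)=\begin{pmatrix}s-t&-1-t^2\\1&s+t\end{pmatrix},\qquad
 B(s)=\begin{pmatrix}st-1&-1-t^2\\1&st+1\end{pmatrix}.
$$
We have
\begin{equation}\label{eq:dets}
 \det A(s)=1+s^2\in\{1,-2,\tfrac14\},\qquad \det B(s)=t^2(1+s^2)\qquad(s\in\Xi).
\end{equation}

For $m\in\Z$ and $n\ge0$, let $g_{m,n}$ be the transport from the right half-edge at
$(2m-1,2n)$ to the right half-edge at $(-1,0)$. We compute it by moving first along
the row and then down the column. We fix scalars by requiring $g_{0,0}=I$ and
\begin{align}
 g_{m+1,n}&=g_{m,n}\,A(s_{m,n})D(\zeta_{m,n}),\label{eq:horizontal}\\
 g_{0,n}&=D(\zeta_0)B(s_1)D(\zeta_1)B(s_2)\cdots D(\zeta_{n-1})B(s_n)D(\zeta_n')
 \qquad(n\ge1).\label{eq:vertical}
\end{align}
Here $s_{m,n},s_i\in\Xi$ and $\zeta_{m,n},\zeta_1,\zeta_2,\ldots\in Z$, while
$\zeta_0$ and $\zeta'_n$ are sixth roots of unity. The $s_i$ and $\zeta_i$ do not
depend on $n$.

The next lemma controls the denominators at the prime $2$, which is inert in $K$.

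\begin{lemma}\label{lem:two}
Put $\nu(x,y)=\max\{|x|_2,\,|2|_2^{1/2}|y|_2\}$ on $K^2$. Let $g$ belong to the group
generated by the matrices $A(s)$, $B(s)$ and $D(\zeta)$, with $s\in\Xi$ and
$\zeta^6=1$. Then
$$
 \nu(gv)=|\det g|_2^{1/2}\,\nu(v)\qquad(v\in K^2).
$$
\end{lemma}

\begin{proof}
It is enough to treat $A(s)$ and $B(s)$. Adjoin $\sqrt2$ to the completion $K_2$ and
use the coordinates $(x,\sqrt2y)$, in which $\nu$ is the maximum norm. We must show
that the largest entry of each matrix has absolute value $|1+s^2|_2^{1/2}$.

Since $t^2\equiv1\pmod4$, both off-diagonal entries now have absolute value
$|2|_2^{1/2}$. If $s=0$, the diagonal entries and $1+s^2$ are units. If
$s=\pm\theta/2$, the diagonal entries have absolute value $|2|_2^{-1}$ and
$1+s^2=1/4$. If $s=\pm\theta$, then $s\equiv t\equiv1\pmod2$, so the diagonal entries
are divisible by $2$, and $1+s^2=-2$. The claim holds in each case.
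\end{proof}

For any prime $\varpi$, any $\beta\in\cO_\varpi$ and $k\ge0$, define
$$
 L_k(\beta)=\{(x,y)\in\cO^2:x\equiv\beta y\pmod{\varpi^k}\}.
$$
Also put
$$
 C_t=\{z:|z+t|\le3\},\qquad U_t=\{z:|z+t|<|t|/2\}.
$$

\begin{proposition}\label{prop:lower}
There is $\kappa>0$ with the following property. To every finite or infinite sign
sequence $\beps$ one can attach points $\alpha_\beps\in C_t$,
$\alpha'_\beps\notin U_t$ and $\beta_\beps\in\cO_\varpi$ such that
\begin{equation}\label{eq:lower}
 F_{\alpha_\beps,\alpha'_\beps}(v)\ge\kappa|\varpi|^k
 \qquad\bigl(k\ge0,\ 0\ne v\in L_k(\beta_\beps)\bigr).
\end{equation}
The points $\alpha_\beps$ are pairwise distinct. If $\beps$ is finite, there is a
loxodromic $\gamma_\beps\in\SL_2(\cO)$ with $\gamma_\beps^+=\alpha_\beps$ and
$\gamma_\beps^-=\alpha'_\beps$.
\end{proposition}

\begin{proof}
Take $e=e_\beps$ and put $G_{m,n}=g_{m,n}/\sqrt{\det g_{m,n}}$, with either choice
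of square root.

\medskip
\noindent\emph{Step 1: the two complex points.}
Let $z\in U_t$, $\zeta\in Z$ and $s\in\Xi$. Since $|1-\zeta|\ge1$, the number
$z'=\zeta z+t=\zeta(z+t)+(1-\zeta)t$ satisfies $|z'|\ge|t|/2\ge10$. Therefore
$$
 |A(s)D(\zeta)z+t|=\left|\frac{sz'-1}{z'+s}\right|\le\frac{2|z'|+1}{|z'|-2}<3.
$$
So $A(s)D(\zeta)$ maps $U_t$ into $C_t$. By \eqref{eq:horizontal},
Lemma~\ref{lem:cone} applies to every row $(G_{m,n})_{m\in\Z}$, with constants
independent of $n$ and $\beps$. Let $\alpha\in C_t$ and $\alpha'\notin U_t$ be the
points it gives for $n=0$.

By Lemma~\ref{lem:flat}, $G_{m,0}^{-1}G_{m,n}$ is proportional to the transport down
a column of length $2n$. For fixed $n$ it takes finitely many values. Hence
$\inf_m|G_{m,n}^{-1}v|$ vanishes for the same vectors $v$ as
$\inf_m|G_{m,0}^{-1}v|$. By \eqref{eq:inf}, every row gives the same pair
$\{\alpha,\alpha'\}$. Consequently, uniformly in $n$,
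\begin{equation}\label{eq:rows}
 F_{\alpha,\alpha'}(v)\asymp\inf_{m\in\Z}|g_{m,n}^{-1}v|^2\,|\det g_{m,n}|.
\end{equation}

\medskip
\noindent\emph{Step 2: the $\varpi$-adic point.}
Modulo $\varpi$ we have
$$
 B(s)\equiv\begin{pmatrix}-1\\1\end{pmatrix}\begin{pmatrix}1&1\end{pmatrix},
 \qquad
 \begin{pmatrix}1&1\end{pmatrix}D(\zeta)\begin{pmatrix}-1\\1\end{pmatrix}=1-\zeta.
$$
For $\zeta\in Z$, the number $1-\zeta$ is $2$ or a root of unity. By
\eqref{eq:vertical}, the reduction of $g_{0,n}$ has rank one for $n\ge1$, with image
spanned by $(-\zeta_0,1)$. So the lattice $g_{0,n}\cO_\varpi^2$ contains a vector
$(\beta_n,1)$. Comparing determinants by \eqref{eq:dets}, we get
$$
 g_{0,n}\cO_\varpi^2=\{(x,y)\in\cO_\varpi^2:x\equiv\beta_ny\pmod{t^{2n}}\}.
$$
These lattices decrease with $n$. Hence $\beta_n$ converges to some
$\beta\in\cO_\varpi$, and $L_{2nN}(\beta)\subset g_{0,n}\cO_\varpi^2$ for all
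$n\ge0$.

\medskip
\noindent\emph{Step 3: proof of \eqref{eq:lower}.}
Let $0\ne v\in L_k(\beta)$, put $n=\lfloor k/(2N)\rfloor$, and let $m\in\Z$. Choose a
nonzero coordinate $x$ of $g_{m,n}^{-1}v$ and put
$$
 \xi=2t^{-2n}x^2\det g_{m,n}\in K^\times.
$$
At primes not dividing $2\varpi$, the matrix $g_{m,n}$ and its inverse are integral,
so $\xi$ is integral. At $\varpi$, the matrices $A(s)D(\zeta)$ and their inverses
are integral. Thus $x\in\cO_\varpi$ by Step~2, and $t^{-2n}\det g_{m,n}$ is a unit.
At $2$, Lemma~\ref{lem:two} gives
$$
 |\xi|_2\le\nu(g_{m,n}^{-1}v)^2\,|\det g_{m,n}|_2=\nu(v)^2\le1.
$$
So $\xi$ is a nonzero element of $\cO$, and $|\xi|\ge1$. Now \eqref{eq:rows} gives
$F_{\alpha,\alpha'}(v)\gg|t|^{2n}\gg|\varpi|^k$.

\medskip
\noindent\emph{Step 4: distinctness.}
By Lemmas~\ref{lem:row} and \ref{lem:flat}, we have $s_{m,0}=0$ and
$\zeta_{m,0}=-\omega^{d_e(2m+1)}$. For two different sign sequences there is a first
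$m\ge0$ at which the values of $\zeta_{m,0}$ differ. The matrix $g_{m,0}$ is the same
for both, and
$$
 \alpha\in g_{m+1,0}C_t=g_{m,0}A(0)(\zeta_{m,0}C_t).
$$
The three discs $\zeta C_t$, $\zeta\in Z$, are disjoint. Hence the two points
$\alpha$ differ.

\medskip
\noindent\emph{Step 5: finite sequences.}
Suppose that $\beps$ has length $j$ and put $h=g_{3^j,0}$. By periodicity,
$g_{r3^j,0}=h^r$ for all $r\in\Z$. By \eqref{eq:cone}, the matrix
$\gamma=h^2/\det h\in\SL_2(K)$ is loxodromic, with $\gamma^+=\alpha$ and
$\gamma^-=\alpha'$. It is integral away from $2$ by \eqref{eq:dets} and
\eqref{eq:horizontal}. By Lemma~\ref{lem:two} it preserves $\nu$. The unit ball of
$\nu$ consists exactly of the vectors that are integral at $2$, so
$\gamma\in\SL_2(\cO)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Take $(\alpha,\alpha',\beta)=(\alpha_\beps,\alpha'_\beps,\beta_\beps)$. This gives
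uncountably many values of $\alpha$. Applying \eqref{eq:lower} with $k=0$ and
$v=(1,0)$ shows that $\alpha'\ne\infty$. Also $|\alpha-\alpha'|\ge7$. For nonzero
$(x,y)\in\cO^2$, the bound \eqref{eq:lower} shows that $x-\beta y\ne0$. Take $k$ to
be its $\varpi$-adic valuation. Then \eqref{eq:lower} and \eqref{eq:F} give
\eqref{eq:forms}.
\end{proof}

\section{Moving the $\varpi$-adic point to infinity}\label{sec:steering}

For Theorem~\ref{thm:main} we need the form $y$ in place of $x-\beta y$. We obtain it
from an infinite product of integer matrices whose partial products move $\beta$
closer and closer to $\infty$. In this section $\varpi$ is any prime of $\cO$.

Fix $\beta\in\cO_\varpi$, a constant $\kappa_0>0$, and disjoint closed discs $C^+$
and $C^-$. For $n\ge1$, call a loxodromic matrix $\gamma\in\SL_2(\cO)$
\emph{$n$-good} if $\gamma\equiv I\pmod{\varpi^n}$, $\gamma^\pm\in C^\pm$, and
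\begin{equation}\label{eq:good}
 F_\gamma(v)\ge\kappa_0|\varpi|^k\qquad\bigl(0\le k\le n,\ 0\ne v\in L_k(\beta)\bigr).
\end{equation}
Positive powers of an $n$-good matrix are $n$-good. Let $H_n$ be the closure in
$\SL_2(\cO_\varpi)$ of the semigroup generated by the $n$-good matrices. If it is
nonempty, it is a closed subsemigroup of a compact group, and hence a group.

\begin{proposition}\label{prop:steering}
Suppose that for every $n\ge1$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item The orbit $H_n\beta$ is a neighbourhood of $\beta$ in $\PP(K_\varpi)$.
 \item There are two $n$-good matrices with different attracting fixed points.
\end{enumerate}
Then the conclusion of Theorem~\ref{thm:main} holds for $\varpi$.
\end{proposition}

\begin{proof}
Choose a closed disc $C$ and an open disc $U\supset C$ such that $C^+$ lies in the
interior of $C$ and $C^-$ misses the closure of $U$. By compactness there is
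$\lambda>1$ such that every $h\in\SL_2(\CC)$ with spectral radius at least $\lambda$
and with $h^\pm\in C^\pm$ maps $U$ into $C$. Let $\cH$ be the bounded set of those
such $h$ whose spectral radius is at most $\lambda^2$. Implicit constants in $\ll$
and $\asymp$ depend only on these data and on $\kappa_0$.

Call an $n$-good matrix \emph{long} if its spectral radius is at least $\lambda$. A
long matrix is a positive power of an element of $\cH$ with the same fixed points.
Since $\gamma^{1+r!}\to\gamma$ in $\SL_2(\cO_\varpi)$ as $r\to\infty$, the nonempty
products of long $n$-good matrices are dense in $H_n$.

\medskip
\noindent\emph{Step 1: construction.}
By (i), there is a point $r_1\in\PP(K)\cap H_1\beta$. Since $\cO$ is a principal
ideal domain, some $G_0\in\SL_2(\cO)$ sends $r_1$ to $\infty$.

Suppose that $r_n=g\beta$ with $g\in H_n$. Choose a nonempty product $w_n$ of long
$n$-good matrices so close to $g$ that
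$$
 r_{n+1}:=w_n^{-1}r_n\in H_{n+1}\beta.
$$
This is possible because $H_{n+1}\beta$ is a neighbourhood of $\beta$. In the
infinite product $w_1w_2\cdots$, write each long matrix as a power of an element of
$\cH$. We obtain a sequence $h_1,h_2,\ldots$ in $\cH$. Put $G_m=G_0h_1\cdots h_m$ for
$m\ge0$ and $G_m=G_0h_1^m$ for $m<0$. Let $\alpha,\alpha'$ be the points given by
Lemma~\ref{lem:cone}.

\medskip
\noindent\emph{Step 2: a lower bound for large $m$.}
Fix $k\ge0$. We claim that there is $m_0=m_0(k)$ such that
\begin{equation}\label{eq:late}
 |G_m^{-1}v|^2\gg|\varpi|^k
 \qquad\bigl(m\ge m_0,\ v=(a,\varpi^kq)\ne0,\ a,q\in\cO\bigr).
\end{equation}
For all large $m$ we can write
$$
 G_m=Gh^i,\qquad G=G_0w_1\cdots w_{n-1}w'\in\SL_2(\cO),\qquad n>k.
$$
Here $w'$ is an initial part of the product $w_n$, and $h\in\cH$ has the same fixed
points as the next factor $\gamma$ of $w_n$. Then
$$
 G^{-1}\infty=w'^{-1}r_n\in H_n\beta.
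$$
All elements of $H_n$ are congruent to $I$ modulo $\varpi^n$. Hence
$G^{-1}(1,0)\in L_k(\beta)$. Since $\varpi^k\cO^2\subset L_k(\beta)$, it follows that
$G^{-1}v\in L_k(\beta)$. The matrix $h$ preserves $F_\gamma$, and the points
$\gamma^\pm$ are uniformly separated. By \eqref{eq:good},
$$
 |G_m^{-1}v|^2\gg F_\gamma(h^{-i}G^{-1}v)=F_\gamma(G^{-1}v)\ge\kappa_0|\varpi|^k.
$$
This proves \eqref{eq:late}.

\medskip
\noindent\emph{Step 3: the Lagrange constants.}
Taking $v=(1,0)$ in \eqref{eq:late} and using \eqref{eq:cone}, we see that
$\alpha\ne\infty$. So we may take $\ell(x,y)=x-\alpha y$, and then
$|\ell'(\alpha,1)|=1$. For nonzero $q\in\cO$, let $a\in\cO$ be nearest to
$q\varpi^k\alpha$ and put $v=(a,\varpi^kq)$. As $|q|\to\infty$,
$$
 |\ell(v)|=\|q\varpi^k\alpha\|,\qquad |\ell'(v)|=(1+o(1))\,|\varpi|^k|q|.
$$
The numbers $\Lambda_m$ are bounded above for $m<m_0$. By \eqref{eq:cone},
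$\inf_{m<m_0}|G_m^{-1}v|$ tends to infinity with $|q|$. For all sufficiently large
$|q|$, \eqref{eq:inf} and \eqref{eq:late} therefore give
$|\ell(v)\ell'(v)|\gg|\varpi|^k$. Hence $c(\varpi^k\alpha)\gg1$. The constant is
independent of $k$ and of the choices made in Step~1.

\medskip
\noindent\emph{Step 4: uncountably many choices.}
In Step~1, the product $w_n$ may begin with any prescribed long $n$-good matrix,
because such a matrix preserves $H_n\beta$. Let $\gamma_1,\gamma_2$ be as in (ii).
For large $r$ the discs $\gamma_1^rC$ and $\gamma_2^rC$ are disjoint. If $w_n$ begins
with $\gamma_i^r$, then $\alpha\in G_0w_1\cdots w_{n-1}\gamma_i^rC$. At every stage we
thus have two choices that lead to different points $\alpha$.
\end{proof}

\section{Counterexamples at every prime}\label{sec:proof}

It remains to verify the hypotheses of Proposition~\ref{prop:steering}. Let $p$ be
the rational prime divisible by $\varpi$. Suppose that $\gamma$ is $n$-good and
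$\gamma\equiv I\pmod{p^2}$. Then $\gamma^s=\exp(s\log\gamma)$ is analytic in
$s\in\Z_p$ and takes values in $H_n$. Put
$$
 \partial_\gamma=\frac{d}{ds}\Big|_{s=0}\gamma^s\beta\in K_\varpi.
$$
This number vanishes only if $(\beta,1)$ is an eigenvector of $\log\gamma$, in which
case $\gamma\beta=\beta$. By the inverse function theorem over $\Q_p$, hypothesis (i)
holds as soon as the numbers $\partial_\gamma$ span $K_\varpi$ over $\Q_p$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We distinguish two cases.

\medskip
\noindent\emph{Case 1: $p\equiv1\pmod3$.}
Here $K_\varpi=\Q_p$. Take the matrices $\gamma_\beps$ of
Proposition~\ref{prop:lower}, for finite $\beps$. By compactness of $\cO_\varpi$, we
can select from them a sequence $\gamma_1,\gamma_2,\ldots$ with distinct attracting
points whose associated points $\beta_j$ converge to some $\beta$. Take $C^+=C_t$ and
$C^-=\PP(\CC)\setminus U_t$, and let $\kappa_0$ be the constant in \eqref{eq:lower}.

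The monic polynomial with roots $\gamma_j^\pm$ is irreducible over $K$, and
$\gamma_j^+$ is its only root in $C^+$. These polynomials are therefore distinct and
pairwise coprime. At most one of them vanishes at $\beta$, so at most one $\gamma_j$
fixes $\beta$.

Fix $n$. For all large $j$ we have $L_k(\beta_j)=L_k(\beta)$ for $k\le n$, and
$\beta$ is not a root of the $j$th polynomial. Let $\gamma$ be a positive power of
such a $\gamma_j$ that is congruent to $I$ modulo $p^{n+2}$. It has the same
eigenvectors as $\gamma_j$. It is $n$-good by \eqref{eq:lower}, and
$\partial_\gamma\ne0$. This proves (i). Two different values of $j$ give (ii).

\medskip
\noindent\emph{Case 2: $p\not\equiv1\pmod3$.}
Now $\overline\varpi$ is a unit multiple of $\varpi$. Complex conjugation extends to
the nontrivial automorphism of the quadratic extension $K_\varpi/\Q_p$. Choose a
prime $l\in\{5,11\}$ different from $p$, and a positive integer $d$ with
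$$
 d\equiv l\pmod{l^2},\qquad d\equiv1\pmod{p^3}.
$$
Let $\beta\in\Z_p$ be a square root of $d$. Let $C^\pm$ be small disjoint discs
centred at $\pm\sqrt d$. For $r\in\{0,l\}$, consider the Hermitian form
$$
 \Phi_r(x,y)=(x-r\theta y)\overline{(x-r\theta y)}-(d+3r^2)\,y\overline y.
$$
It takes rational integer values on $\cO^2$. The prime $l$ is inert in $K$ and
divides $d+3r^2$ exactly once, so $\Phi_r$ has no nontrivial zero in $\cO^2$. On the
other hand $\Phi_r(\beta,1)=0$. If $x\equiv\beta y\pmod{\varpi^k}$, then also
$\overline x\equiv\beta\overline y\pmod{\varpi^k}$, and so $\varpi^k$ divides
$\Phi_r(x,y)$. Thus
\begin{equation}\label{eq:hermitian}
 |\Phi_r(v)|\ge|\varpi|^k\qquad\bigl(k\ge0,\ 0\ne v\in L_k(\beta)\bigr).
\end{equation}

The equations $\Phi_r(z,1)=0$ define two circles in $\CC$, which meet exactly at
$\pm\sqrt d$. The stabilizer of $\Phi_r$ in $\SL_2(\cO)$ is an arithmetic Fuchsian
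group of finite covolume \cite[Chapter~9]{MR}, so its limit set is the whole circle.
In a non-elementary discrete group, the pairs of fixed points of loxodromic elements
are dense among the pairs of limit points \cite[Section~5.3]{Beardon}. Hence there is
a loxodromic $\gamma_r\in\SL_2(\cO)$ that preserves $\Phi_r$ and has its fixed points
on the circle, with $\gamma_r^\pm\in C^\pm$ and $\gamma_r^+\ne\sqrt d$. In particular
$\gamma_0^+\ne\gamma_l^+$.

Both eigenvectors of $\gamma_r$ are zeros of $\Phi_r$. Expanding $v$ in these
eigenvectors gives $|\Phi_r(v)|\ll F_{\gamma_r}(v)$. By \eqref{eq:hermitian}, there
is $\kappa_0>0$ such that $\gamma_0$ and $\gamma_l$ satisfy \eqref{eq:good} for all
$n$. Given $n$, replace them by positive powers congruent to $I$ modulo $p^{n+2}$.
They are then $n$-good, and (ii) holds.

Neither matrix fixes $\beta$. Indeed, $z^2-d$ is irreducible over $K$, so a matrix
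fixing $\beta$ would have complex fixed points $\pm\sqrt d$. Thus
$\partial_{\gamma_r}\ne0$. Differentiating $\Phi_r(\gamma_r^s\beta,1)=0$ at $s=0$
gives
$$
 \operatorname{Tr}_{K_\varpi/\Q_p}\bigl((\beta+r\theta)\,\partial_{\gamma_r}\bigr)=0.
$$
The elements $\beta$ and $\beta+l\theta$ form a basis of $K_\varpi$ over $\Q_p$, and
the trace form is nondegenerate. Hence $\partial_{\gamma_0}$ and
$\partial_{\gamma_l}$ are linearly independent over $\Q_p$. This proves (i).

\medskip
In both cases Proposition~\ref{prop:steering} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $\alpha$ and $\kappa$ from Theorem~\ref{thm:main}. Let $E$ be the set of nonzero
$q\in\cO$ with $|q|\,|q|_\varpi\|q\alpha\|<\kappa/2$. If $q=\varpi^kq'$ with
$\varpi\nmid q'$, this product equals $|q'|\,\|q'\varpi^k\alpha\|$. So $E$ has only
finitely many elements of each valuation $k$. Therefore
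$$
 \psi(X)=\tfrac12\min\bigl(\{X\}\cup\{|q|_\varpi^{-1}:q\in E,\ |q|\ge X\}\bigr)
$$
tends to infinity with $X$. No $q\in E$ satisfies $|q|_\varpi^{-1}\le\psi(|q|)$, and
the corollary holds with the constant $\kappa/2$.
\end{proof}

\end{document}
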